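# Fully localised solitary water waves of arbitrarily large momentum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the full three-dimensional gravity–capillary water-wave problem in finite depth. For Bond number $\beta\ge 1/3$ we prove that the energy has a global minimiser at every positive momentum. For $0<\beta<1/3$ the same holds at every momentum above a threshold. No smallness or graph condition is imposed. The minimisers are fully localised solitary waves. They solve the steady Euler equations weakly, and they are classical outside a compact set which, up to a set of zero area, consists of points where the surface touches itself or the bed. For $\beta\ge1/3$ and small momentum they are classical everywhere. As the momentum tends to infinity, the speed tends to zero and the free boundary descends to the bed. The set of minimisers is energetically stable with no a priori bound on the perturbed surface.

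## 1. Introduction

### 1.1 The problem and earlier results

Normalise depth, density and gravity to $1$, and let $\beta>0$ be the surface tension. A wave with velocity potential $\phi$ travels with speed $c$ in the $x$-direction if $\Phi=\phi-cx$ satisfies
$$
\begin{cases}
\Delta\Phi=0&\text{in the water},\\
\partial_n\Phi=0&\text{on the free surface and the bed }\{z=0\},\\
\tfrac12|\nabla\Phi|^2+z-1+\beta\kappa=\tfrac12c^2&\text{on the free surface}.
\end{cases}\tag{1.1}
$$
Here $\kappa$ is the divergence of the unit normal pointing into the air. The wave is *fully localised* if the surface tends to $z=1$ in every horizontal direction. The infimum of the speeds of linear waves is
$$
c_*=\inf_{k>0}\Big((1+\beta k^2)\frac{\tanh k}{k}\Big)^{1/2}\in(0,1],
$$
and $c_*=1$ exactly when $\beta\ge1/3$.

Ehrnström and Groves [10, 11] constructed small fully localised waves for a model of (1.1), the full-dispersion KP equation. For (1.1) itself the following is known.

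- Groves and Sun [13] proved existence for $\beta>1/3$. Buffoni, Groves and Wahlén treated $\beta<1/3$ [6] and infinite depth [7].
- Gui, Lai, Liu, Wei and Yang [15] obtained waves close to the explicit KP-I lump. Groves and Wahlén [14] did so for Beltrami flows.
- Buffoni, Groves, Sun and Wahlén [5] minimised the energy at small momentum, for $\beta>1/3$, over graphs in a neighbourhood of $0$ in $H^3(\mathbb R^2)$. They proved that the set of minimisers is stable *as long as the perturbed surface stays in that neighbourhood*.
- For $\beta=0$, sufficiently regular fully localised waves do not exist [19].

All these constructions are perturbative: the amplitude is small and $c$ is close to $c_*$. A global theory has recently been obtained for doubly periodic waves [20]. To our knowledge there has been no existence result for fully localised waves beyond small amplitude, and none for $\beta=1/3$.

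We carry out Benjamin's programme [2], minimising the energy at fixed momentum, with no restriction on the size or geometry of the surface.

### 1.2 States

Write points of $\mathbb R^3$ as $(\xi,z)$ with $\xi=(x,y)$. Put $S=\{z>0\}$ and $L=\{0<z<1\}$, and write $\hat U=U\times\mathbb R$ for $U\subset\mathbb R^2$. Discs in $\mathbb R^2$ are denoted by $D_R$ and balls in $\mathbb R^3$ by $B_r$. Let $T_\tau s=\max(-\tau,\min(s,\tau))$. We use the standard theory of $BV$ functions [1]. A real function $v$ is in $GSBV$ if every $T_\tau v$ is in $SBV_{\rm loc}$. Its approximate gradient is $\nabla v$ and its jump set is $J_v$.

Consider pairs $X=(\Omega,\phi)$ such that

- $\Omega\subset S$ is the water, and the air $A=S\setminus\Omega$ has locally finite perimeter in $\mathbb R^3$;
- $\phi\in GSBV(S)$ vanishes on $A$.

Write $D1_A=\nu\,\mathcal H^2|_{\partial^*A}$. Let $J$ be the part of $J_\phi$ where $\Omega$ has density one, and define
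$$
\Gamma=\partial^*A\cup J,\qquad \mu=\mathcal H^2|_{\partial^*A}+2\mathcal H^2|_J,\qquad \sigma=\mu-D_z1_A\ge0 .
$$
On $J$ two sheets of the surface touch, so $J$ is counted twice, as in [4]. On $\Gamma_0=\partial^*A\cap\{z=0\}$ the surface touches the bed. The measure $\sigma$ is the excess of area over projected area. For Borel $U\subset\mathbb R^2$ put
$$
V(U)=\beta\sigma(\hat U)+\int_{\hat U\cap(\Omega\triangle L)}|z-1|,\qquad K(U)=\int_{\hat U}|\nabla\phi|^2,\qquad E(U)=V(U)+\tfrac12K(U).
$$
We call $X$ a **state** if its energy $E(X):=E(\mathbb R^2)$ is finite. In Section 2 we define the momentum $P(X)$ of every state. For a smooth decaying graph $z=1+\eta(\xi)$ these are the usual conserved quantities
$$
E=\frac12\int_\Omega|\nabla\phi|^2+\int\Big(\frac{\eta^2}{2}+\beta\big(\sqrt{1+|\nabla\eta|^2}-1\big)\Big)d\xi,\qquad P=\int\eta\,\partial_x\big[\phi(\xi,1+\eta)\big]\,d\xi .
$$
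Let $\mathcal E(p)=\inf\{E(X):P(X)=p\}$, and let $\mathcal M_p$ be the set of minimisers.

A function $v\in GSBV(S)$ is *admissible* if $v=0$ on $A$, $J_v\subset\Gamma$ up to a null set, and $\nabla v\in L^2(\hat D_R)$ for all $R$. These functions form a vector space [8, Prop. 2.3].

### 1.3 Results

**Theorem 1 (existence).** *For every $\beta>0$ there is $p_*\in[0,\infty)$, with $p_*=0$ if $\beta\ge1/3$, such that $\mathcal M_p\ne\emptyset$ for every $p>p_*$. Each $X\in\mathcal M_p$ is a weak solution of the steady Euler equations with a speed $c$ satisfying $0<c\le\mathcal E(p)/p<c_*$. That is, with $\mathbf u=\nabla\phi-ce_1$ and pressure $\Pi=\frac12(c^2-|\mathbf u|^2)+1-z$,*
$$
\int_\Omega\mathbf u\cdot\nabla\psi=0,\qquad \int_\Omega\big((\mathbf u\otimes\mathbf u+\Pi I):\nabla Y-Y_3\big)=\beta\int\operatorname{div}_\Gamma Y\,d\mu \tag{1.2}
$$
*for all admissible $\psi$ with bounded support and all $Y\in C_c^\infty(\mathbb R^3;\mathbb R^3)$ tangent to the bed.*

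Call a point of $\bar S$ *regular* if it has a neighbourhood in which $J\cup\Gamma_0$ is null, $\partial A$ is a smooth (possibly empty) surface in $S$, and $\Phi$ is smooth up to the boundary and solves (1.1). Let $\Sigma$ be the set of all other points. Call $X$ *classical over* an open set $U\subset\mathbb R^2$ if $\Sigma\cap\hat U=\emptyset$ and $\Omega\cap\hat U=\{0<z<1+\eta(\xi)\}$ with $\eta>-1$ smooth.

**Theorem 2 (regularity).** *Let $p>p_*$ and $X\in\mathcal M_p$.*

1. *$\Sigma$ is compact and $\mathcal H^2(\Sigma\setminus(J\cup\Gamma_0))=0$. In particular, almost every point of the air–water interface is regular.*
2. *$X$ is classical outside a disc, and $|\eta|+|\nabla\eta|\to0$ as $|\xi|\to\infty$.*
3. *For each $d>0$ there is $\beta_d$, independent of $p$, with the following property. If $\beta\ge\beta_d$, then over each unit disc either $X$ is classical or all the water lies below height $d$. In particular $\Sigma\subset\{z\le d\}$.*

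**Theorem 3 (from small to large amplitude).** *Fix $\beta>0$ and let $X\in\mathcal M_p$, $p>p_*$.*

1. *If $\beta\ge1/3$ and $p$ is small, then $X$ is classical over $\mathbb R^2$. As $p\to0$, $c\to1$ and $\|\eta\|_{C^1}\to0$.*
2. *As $p\to\infty$, $\mathcal E(p)\to\infty$, $c\le Cp^{-1/3}$ and $\operatorname{dist}(\operatorname{spt}\mu,\{z=0\})\le Cp^{-1/3}$.*

Define
$$
\mathrm d(X,X')=\int_S|\nabla\phi-\nabla\phi'|^2+\int_{\Omega\triangle\Omega'}|z-1|+|\sigma(\mathbb R^3)-\sigma'(\mathbb R^3)| .
$$

**Theorem 4 (stability).** *Let $p>p_*$ and $\epsilon>0$. There is $\delta>0$ such that every state with $E(X)\le\mathcal E(p)+\delta$ and $|P(X)-p|\le\delta$ satisfies $\mathrm d(X,\mathcal M_p)<\epsilon$.*

Hence any evolution through states that starts from such a state, conserves $P$ and does not increase $E$ stays near $\mathcal M_p$ for as long as it exists. This remains true if the surface overturns or sheds droplets.

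We do not prove that $\Sigma$ is empty for large $p$, and we expect that contact does occur there. We make no claim about uniqueness of minimisers or global solvability of the Cauchy problem.

In Sections 2–4, constants $C$ depend only on $\beta$ and on indicated parameters.

## 2. The momentum

### 2.1 Vertical lines

Let $\Omega_\xi$ be the vertical section of $\Omega$, and put $\eta(\xi)=|\Omega_\xi|-1$. One-dimensional rearrangement gives
$$
\max\Big(\tfrac12\eta(\xi)^2,\ \tfrac14|(\Omega\triangle L)_\xi|^2\Big)\le\int_{(\Omega\triangle L)_\xi}|z-1|\,dz. \tag{2.1}
$$
By slicing [1, §3.11], the number of downward jumps of $z\mapsto1_A(\xi,z)$ has integral at most $\sigma(\hat U)/2$ over $U$. So almost every vertical line has finitely many jumps. Since $|\Omega_\xi|<\infty$, there is one more upward jump than downward. Therefore
$$
\mu(\hat U)=|U|+\sigma(\hat U). \tag{2.2}
$$

For $0<\delta\le\frac12$, call $\xi$ *$\delta$-good* if $\Omega_\xi=(0,1+\eta(\xi))$, $|\eta(\xi)|<\delta$, and the line over $\xi$ misses $J$. Admissible functions belong to $H^1(\Omega_\xi)$ on almost every good line. Let $N$ be the set of points of $U$ that are not $\delta$-good. The count of downward jumps, the bound $2\mathcal H^2|_J\le\sigma$, (2.1) and (2.2) give
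$$
|N|+|\Omega\cap\hat N|+\mu(\hat N)\le C_\delta V(U). \tag{2.3}
$$
Since $\mu=D_z1_A+\sigma$, it follows that for bounded Borel $g\ge0$
$$
\int_{\hat U}g\,d\mu\le\int_{U\setminus N}g(\xi,1+\eta)\,d\xi+C_\delta(\sup g)V(U),\qquad \mu(\hat U\cap\{z\le1-\delta\})\le C_\delta V(U). \tag{2.4}
$$
We often use $\nu_1^2+\nu_2^2\le2(1-\nu_3)$.

Let $Z$ be a cylinder of fixed shape and size $\ell$, and let $v\in SBV(Z)$ have $|v|\le\tau$ and median $m$. The $BV$ Poincaré inequality for $(v-m)|v-m|$, followed by Young's inequality, gives
$$
\int_Z|v-m|^2\le C\ell^2\int_Z|\nabla v|^2+C\ell\tau^2\mathcal H^2(J_v). \tag{2.5}
$$

### 2.2 Definition of $P$

The integral $\int_\Omega\phi_x$ need not converge, so we subtract a horizontal gradient. For a locally Lipschitz function $f(\xi)$ put $w=(\phi-f)1_\Omega$ and
$$
Q_f(U)=E(U)+\int_U(2+\eta)|\nabla f|^2+\int_{\hat U}|T_1w|^2 .
$$
Call $f$ a *profile* of $X$ if $Q_f(\mathbb R^2)<\infty$.

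**Lemma 2.1.** *There is $\epsilon_0\in(0,1)$ such that every state has a smooth profile $f$, called standard, with the following property. If $j\in\mathbb Z^2$ and $E(D_5(j))\le\epsilon_0$, then*
$$
Q_f(D_1(j))+\sup_{D_1(j)}\big(|\nabla f|^2+|\nabla^2f|^2\big)\le CE(D_5(j)).
$$

*Proof.* Let $m_j$ be a median of $\phi$ on $\Omega\cap Z_j$, where $Z_j=D_3(j)\times(0,\frac12)$. Then $0$ is a median of $v_j=T_1(\phi-m_j)1_\Omega$ on $Z_j$. By (2.5) and (2.4), $\int_{Z_j}v_j^2\le CE(D_3(j))$. Integrating $\phi_z$ along $\frac12$-good lines and using (2.3) on the others, we get
$$
\int_{\hat D_3(j)}v_j^2\le CE(D_3(j)).
$$
Suppose $E(D_5(j))\le\epsilon_0$ with $\epsilon_0$ small. Then $|\Omega\cap\hat D_1(j)|\ge1$ by (2.1). For $|i-j|<2$, integrate the square of $|T_1(m_i-m_j)|\le|v_i|+|v_j|$ over this set. As $\epsilon_0$ is small, we obtain $|m_i-m_j|^2\le CE(D_5(j))$.

Let $f=\sum_j m_j\zeta(\cdot-j)$, where $\zeta\in C_c^\infty(D_1)$ and $\sum_j\zeta(\cdot-j)=1$. The estimate follows. It applies to all but finitely many $j$, so $f$ is a profile. ∎

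Let $\chi_R=\chi_1(\cdot/R)$, where $\chi_1\in C_c^\infty(D_2;[0,1])$ equals $1$ on $D_1$. Given a profile and $0<\tau\le1$, let $\lambda_\tau$ be minus the jump part of $D_x(T_\tau w)$ in $S$. On $\partial^*A\cap S$ its density is $\nu_1T_\tau w$, with the trace taken from the water. On $J$ its density is at most $2\tau$ in modulus.

**Lemma 2.2.** *The limit*
$$
P(X)=\lim_{R\to\infty}P_R,\qquad P_R=\int_\Omega\chi_R\phi_x-\int_{\mathbb R^2}\chi_Rf_x,
$$
*exists and does not depend on the profile $f$. Moreover*
$$
P(X)=\int\eta f_x\,d\xi+\int_{\{|w|>\tau\}}w_x+\lambda_\tau(S), \tag{2.6}
$$
$$
|P(X)|\le CQ_f(\mathbb R^2),\qquad |P(X)-P_R|\le C(q+\sqrt q),\quad q=Q_f(\mathbb R^2\setminus D_R). \tag{2.7}
$$

*Proof.* On a $\frac12$-good line, $\sup|T_1w|^2\le C\int(|T_1w|^2+\phi_z^2)\,dz$. So (2.4) and Cauchy–Schwarz give
$$
\int_{\partial^*A\cap S\cap\hat U}|T_1w|^2\,d\mathcal H^2+|\lambda_\tau|(\hat U)+\tau\int_{\hat U\cap\{|w|>\tau\}}|\nabla w|\le CQ_f(U). \tag{2.8}
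$$
For $\chi\in C_c^\infty(\mathbb R^2)$ we have $D_x(\chi T_\tau w)(S)=0$, that is,
$$
\int_\Omega\partial_x(\chi T_\tau w)=\int\chi\,d\lambda_\tau. \tag{2.9}
$$
Hence
$$
P_R=\int\chi_R\eta f_x+\int_{\{|w|>\tau\}}\chi_Rw_x+\int\chi_R\,d\lambda_\tau-\int_\Omega(\partial_x\chi_R)T_\tau w .
$$
For $R\ge1$, (2.1) gives $\int_\Omega|\nabla\chi_R|^2\le C(1+\sqrt q)$. So the last term is at most $C(q+\sqrt q)$. This proves (2.6), and with $\tau=1$ it proves (2.7).

Let $g$ be the difference of two profiles. Then $\nabla g\in L^2$, and $T_1g\in L^2(\mathbb R^2)$ by (2.3). The function $g-T_1g$ vanishes outside a set of finite measure, so its gradient is in $L^1$, and it is in $L^2$ by Sobolev's inequality. Thus $g\in L^2$ and $\int\chi_Rg_x=-\int g\,\partial_x\chi_R\to0$. ∎

We record some consequences.

- $P$ is invariant under horizontal translations and under adding a constant to $\phi$ on $\Omega$, and $P(\Omega,t\phi)=tP(\Omega,\phi)$.
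- If two states agree outside some $\hat D_R$, they share a profile, and their momenta differ by $\int(\phi'_x-\phi_x)$.
- Call a state *compact* if it equals $(L,0)$ outside some $\hat D_R$. Then $P=\int\phi_x$.
- For a smooth bounded graph whose surface potential has gradient in $L^2$, that potential is a profile $f$. Then $w\in L^2$ vanishes on the surface, and $P=\int\eta f_x$, as stated in §1.2.

**Lemma 2.3 (cutting).** *Let $R\ge10$ and $\epsilon:=E(D_{6R}\setminus D_R)\le\epsilon_0$. There are states $X'$ and $X''$, with $X'=(L,0)$ outside $\hat D_{4R}$, such that*
$$
|E(X')-E(D_R)|+|E(X'')-E(\mathbb R^2\setminus D_{6R})|+|P(X')+P(X'')-P(X)|\le C\sqrt\epsilon .
$$

*Proof.* Let $f$ be the standard profile and $U=\{2R<|\xi|<5R\}$. Then $Q_f(U)+\sup_U|\nabla f|^2\le C\epsilon$. Let $m$ be the mean of $f$ on $U$. Take $\chi\in C_c^\infty(U)$ equal to $1$ on $U'=\{3R<|\xi|<4R\}$, with $|\nabla\chi|\le C/R$. Then $g=\chi(f-m)$ satisfies $\|\nabla g\|_2^2+\|\nabla g\|_\infty^2\le C\epsilon$. Put
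$$
\tilde X=(\Omega,\tilde\phi),\qquad\tilde\phi=\phi-g1_\Omega-\chi T_1w .
$$
Its energy over $U$ is at most $C\epsilon$. By (2.9) and (2.8),
$$
|P(\tilde X)-P(X)|=\Big|\int\eta g_x+\int\chi\,d\lambda_1\Big|\le C\epsilon .
$$
Over $U'$, the state $\tilde X$ coincides with $(L,m1_L)$ outside $G=(\Omega\triangle L)\cup\{|w|>1\}$. By (2.1), $|G\cap\hat U'|\le CR\sqrt\epsilon$. Choose a generic $\rho\in(3R,4R)$ such that $G\cap\{|\xi|=\rho\}$ has area at most $C\sqrt\epsilon$.

Let $X'$ equal $(\Omega,\tilde\phi-m1_\Omega)$ over $D_\rho$ and $(L,0)$ elsewhere. Let $X''$ equal $(L,m1_L)$ over $D_\rho$ and $\tilde X$ elsewhere. New surface is created only in $G\cap\{|\xi|=\rho\}$, and $P(X')+P(X'')=P(\tilde X)$. ∎

## 3. The energy–momentum curve

The next lemma says that a state with thinly spread energy obeys the sharp bound of linear theory, however rough it is.

**Lemma 3.1.** *If $E(X_n)>0$ and $\sup_\xi E_n(D_5(\xi))\to0$, then $\limsup c_*|P(X_n)|/E(X_n)\le1$.*

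*Proof.* Fix $\delta\in(0,\frac18)$ and $\tau\in(0,1)$. We drop the index $n$ and write $E,V,K$ for the totals. The symbol $o(\cdot)$ refers to $n\to\infty$ with $\delta,\tau$ fixed. The standard profile satisfies
$$
Q_f(\mathbb R^2)+\|\nabla^2f\|_2^2\le CE,\qquad\|\nabla f\|_\infty+\sup_jQ_f(D_1(j))=o(1).
$$
Put $W=T_\tau w$, $G=\{|w|>\tau\}$ and $h=1-2\delta$.

*Step 1: $G$ is negligible.* By (2.8), the $BV$ norm of $(T_1w)^2$ on $D_1(j)\times(0,\infty)$ is at most $CQ_f(D_1(j))$. Sobolev's inequality gives $\tau^2|G\cap\hat D_1(j)|^{2/3}\le CQ_f(D_1(j))$. Taking the power $3/2$ and summing, we get $|G|=o(E)$. So (2.6) becomes
$$
P=\int\eta f_x+\int_{\partial^*A\cap S}W\nu_1+O(\tau E)+o(E). \tag{3.1}
$$

*Step 2: a smooth potential.* Extend $W$ evenly across the bed. Let $\varrho_\delta$ be a radial mollifier supported in $B_\delta$, and set
$$
\psi=\varrho_\delta*(f+W),\qquad\varphi=\psi(\cdot,h),\qquad\omega=(\varrho_\delta*W)(\cdot,h).
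$$
Then $|\omega|\le\tau$ and $\|\omega\|_{H^2}^2+\|\nabla^2\varphi\|_2^2\le C_\delta E$.

The approximate gradient of $f+W$ is $\nabla\phi$ on $\Omega\setminus G$ and $\nabla f$ on $A\cup G$. The part of $A\cup G$ below $z=1-\delta$ has volume at most $C_\delta E$. The jump part of $D(f+W)$ is bounded by $2\mu$. By (2.4), on $\{0<z<h\}$ its mollification has $L^1$ norm at most $C_\delta E$ and $L^\infty$ norm $o(1)$. Hence $\int_{0<z<h}|\nabla\psi|^2\le K+o(E)$.

The least Dirichlet integral in this slab with upper trace $\varphi$ is $\int|k|^{-1}\tanh(h|k|)\,|\widehat{\nabla\varphi}|^2$. Since $\tanh(hs)\ge h\tanh s$,
$$
h\int\frac{\tanh|k|}{|k|}|\widehat{\nabla\varphi}|^2\,dk\le K+o(E). \tag{3.2}
$$

*Step 3: the trace of $W$ is close to $\omega$.* Apply (2.5) to $W$ on $Z=D_{2\delta}(\xi_0)\times(h-\delta,h+\delta)$ for $\xi_0\in\delta\mathbb Z^2$. On $D_\delta(\xi_0)$ we have $|\omega-m|^2\le C\delta^{-3}\int_Z|W-m|^2$. Summing and using (2.4),
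$$
\int_{|z-h|<\delta}|W-\omega|^2\le(C\delta^2+C_\delta\tau^2)E .
$$
On a $\delta$-good line,
$$
|W(\xi,1+\eta)-\omega(\xi)|^2\le\frac C\delta\int_{|z-h|<\delta}|W-\omega|^2\,dz+C\delta\int\phi_z^2\,dz .
$$
So (2.4) gives $\int_{\partial^*A\cap S}|W-\omega|^2\le(C\delta+C_\delta\tau^2)E$.

Let $\pi$ be the vertical projection. Then $D\eta=-\pi_\#\big((\nu_1,\nu_2)\mathcal H^2|_{\partial^*A}\big)$, and so $\int_{\partial^*A}\omega\nu_1=\int\eta\omega_x$. Also $\|\nabla(f-\varrho_\delta*f)\|_2\le C\delta\sqrt E$. Let $\eta'$ be a mollification of $\eta$ at scale $\tau$. Then $|\int(\eta-\eta')\varphi_x|\le\tau\|\eta\|_2\|\nabla^2\varphi\|_2$. Inserting these estimates in (3.1),
$$
\Big|P-\int\eta'\varphi_x\Big|\le(C\sqrt\delta+C_\delta\tau)E+o(E). \tag{3.3}
$$

*Step 4: conclusion.* Let $\varrho$ be the mollifier defining $\eta'$. By Cauchy–Schwarz and (2.2),
$$
|\nabla\eta'|^2\le2(\varrho*\pi_\#\mu)(\varrho*\pi_\#\sigma)=(2+o(1))\,\varrho*\pi_\#\sigma .
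$$
With (2.1), this gives $\int(\eta'^2+\beta|\nabla\eta'|^2)\le2V+o(E)$. By Plancherel, the definition of $c_*$ and (3.2),
$$
c_*\Big|\int\eta'\varphi_x\Big|\le h^{-1/2}\big(2V+o(E)\big)^{1/2}\big(K+o(E)\big)^{1/2}\le h^{-1/2}E+o(E).
$$
Combine this with (3.3), and let $n\to\infty$, then $\tau\to0$, then $\delta\to0$. ∎

**Proposition 3.2.** *The function $\mathcal E$ is even. On $[0,\infty)$ it is concave, nondecreasing and unbounded, with $\mathcal E(0)=0$, $\mathcal E'_+(0)=c_*$ and $\mathcal E(p)\le Cp^{2/3}$. Consequently $\mathcal E$ is $1$-Lipschitz, and*
$$
p_*:=\max\{p\ge0:\mathcal E(p)=c_*p\}
$$
*is finite. If $\beta\ge1/3$, then $p_*=0$.*

*Proof.* *Upper bound.* Take $\Omega=L$ and $\phi=-a1_{\{x>0\}}\chi_\ell 1_L$. Then $P=ba\ell$ with a fixed $b>0$, and $E\le C(a^2+\ell)$. The choice $\ell=a^2$ gives $\mathcal E(p)\le Cp^{2/3}$.

Rescaling $\phi$ shows that $\mathcal E$ is even and that $\mathcal E(p)\le\mathcal E(tp)\le t^2\mathcal E(p)$ for $t\ge1$. So $\mathcal E$ is continuous, and nondecreasing on $[0,\infty)$.

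*Concavity.* Let $R\to\infty$ in Lemma 2.3. Then $E(X'')\to0$, so $P(X'')\to0$ by Lemma 2.1 and (2.7). Hence, after rescaling $\phi'$, the infimum $\mathcal E(p)$ may be taken over compact states.

We now use the reflection argument of [3]. Let $X$ be compact with $P(X)=p$, and let $0<q<2p$. Choose $y_0$ with $2\int_{\{y<y_0\}}\phi_x=q$. Reflecting each half of $X$ across $\{y=y_0\}$ creates no new surface. This gives two states with momenta $q$ and $2p-q$ and total energy at most $2E(X)$. So $\mathcal E(q)+\mathcal E(2p-q)\le2\mathcal E(p)$, and $\mathcal E$ is concave.

*Slope at $0$.* Lemma 3.1 gives $\mathcal E'_+(0)\ge c_*$. Conversely, take the graph state
$$
\eta=ta\chi_R\cos kx,\qquad\phi=t\chi_R\sin kx\,\frac{\cosh kz}{\cosh k}.
$$
As $t\to0$ and then $R\to\infty$, the ratio $E/P$ tends to $(k\tanh k+a^2(1+\beta k^2))/(2ak)$. Its infimum over $a,k>0$ is $c_*$.

*Unboundedness.* We show that $|P|$ is bounded on $\{E\le M\}$, by induction on $M$ in steps of $\epsilon_0/2$. If $E(D_5(\xi))\le\epsilon_0$ for all $\xi$, then $|P|\le CM$. Otherwise translate so that $E(D_5)>\epsilon_0$. By pigeonhole, Lemma 2.3 applies for some $R\le R(M)$ with error at most $\epsilon_0/2$. Then $E(X'')\le M-\epsilon_0/2$, and $|P(X')|\le C(M)$ by Cauchy–Schwarz.

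*The case $\beta\ge1/3$.* Here $c_*=1$. Take the graph state with $\phi=\varphi(\xi)=\epsilon\Xi(\epsilon x,\epsilon^2y)$ and $\eta=\varphi_x$, where $\Xi\in C_c^\infty(\mathbb R^2)$. Then $P=\epsilon\int\Xi_x^2$ and
$$
E-P\le\frac12\int\big(\varphi_y^2+\beta|\nabla\varphi_x|^2+\varphi_x|\nabla\varphi|^2\big)=\frac{\epsilon^3}2\int\big(\Xi_y^2+\beta\Xi_{xx}^2+\Xi_x^3\big)+O(\epsilon^5).
$$
Let $\Xi$ be a large multiple of a function with $\int\Xi_x^3<0$. Then $\mathcal E(p)<p$ for all small $p>0$, and by concavity for all $p>0$. ∎

Let $0<q<p$ and $p>p_*$. Concavity gives $\mathcal E(q)\ge(q/p)\mathcal E(p)$. Equality would make $\mathcal E$ linear on $[0,p]$ with slope $c_*$, which is false. Hence
$$
\mathcal E(p)<\mathcal E(q)+\mathcal E(p-q). \tag{3.4}
$$

## 4. Proof of Theorems 1 and 4

Let $p>p_*$, $P(X_n)\to p$ and $E(X_n)\to\mathcal E(p)$. We show that, after translations and passage to a subsequence, $\mathrm d(X_n,X)\to0$ for some $X\in\mathcal M_p$. This gives existence and Theorem 4.

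*Tightness.* We follow the concentration–compactness scheme [17]. Since $\mathcal E(p)<c_*p$, Lemma 3.1 allows us to translate so that the measures $E_n(\cdot)$ converge vaguely to a measure of mass $\alpha>0$.

Suppose $\alpha<\mathcal E(p)$. Choose $R_n\to\infty$ so slowly that $E_n(D_{R_n})$ and $E_n(D_{6R_n})$ both tend to $\alpha$. Lemma 2.3 gives
$$
E(X_n')\to\alpha,\qquad E(X_n'')\to\mathcal E(p)-\alpha,\qquad P(X_n')+P(X_n'')\to p .
$$
Both limiting energies are below $\mathcal E(p)$, so $\limsup|P(X_n')|<p$ and $\limsup|P(X_n'')|<p$. Along a subsequence, therefore, $P(X_n')\to q\in(0,p)$. Then $\mathcal E(q)+\mathcal E(p-q)\le\mathcal E(p)$, contradicting (3.4). So the measures $E_n$ are tight.

Outside a fixed disc, the standard profiles $f_n$ satisfy the estimate of Lemma 2.1. Subtract a constant from $\phi_n$ and $f_n$ so that $f_n$ vanishes at a fixed point there. Then multiply $f_n$ by a fixed smooth function that vanishes on the disc and equals $1$ near infinity. The new profiles are bounded in $C^2_{\rm loc}$, and
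$$
\sup_nQ_{f_n}(\mathbb R^2)<\infty,\qquad\lim_{R\to\infty}\sup_nQ_{f_n}(\mathbb R^2\setminus D_R)=0. \tag{4.1}
$$
We may assume that $f_n\to f$ in $C^1_{\rm loc}$ and $\nabla\phi_n\rightharpoonup\mathbf v$ in $L^2(S)$.

*The limit state.* Ambrosio's theorem [1, Thms 4.7, 4.8] concerns uniformly bounded $SBV$ functions with bounded Dirichlet integrals and bounded jump areas. It states that a subsequence converges a.e. to an $SBV$ function, that the gradients converge weakly, and that the jump area is lower semicontinuous. Apply it locally to $u_n=1_{\Omega_n}(2+\arctan\phi_n)$. The limit is $u=1_\Omega(2+\arctan\phi_\infty)$, with $\phi_\infty$ taking values in $[-\infty,\infty]$. The gravitational energy bound gives $1_{\Omega_n}\to1_\Omega$ in every $L^1(\hat D_R)$.

Let $G=\Omega\cap\{|\phi_\infty|=\infty\}$. By Fatou's lemma and (4.1), $|G|<\infty$. Ambrosio's theorem for the truncations $T_k\phi_n$ shows that $\mathbf v=\nabla\phi_\infty$ on $\Omega\setminus G$. Also $\mathbf v=0$ on $A$. Since $k^{-1}|T_k\phi_\infty|1_\Omega\to1_G$, we have $|D1_G|\le\mathcal H^2|_{J_u}$ in $S$. Define
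$$
\phi=\phi_\infty\ \text{ on }\Omega\setminus G,\qquad\phi=ax\ \text{ on }G,\qquad\phi=0\ \text{ on }A,
$$
where $a$ is the mean of $v_1$ on $G$ (or $0$ if $|G|=0$). Then $\phi\in GSBV$ and $J_\phi\subset J_u$. By Jensen's inequality $\|\nabla\phi\|_2\le\|\mathbf v\|_2$, with equality only if $\nabla\phi=\mathbf v$.

In $S$, the measure $\mu_n$ has density $1_{\{u_n^+\ne0\}}+1_{\{u_n^-\ne0\}}$ on $J_{u_n}$. For $s\ne t$ and a unit vector $e$,
$$
1_{\{s\ne0\}}+1_{\{t\ne0\}}=\sup\{(F(s)-F(t))\cdot e:\ F\in C(\mathbb R;\mathbb R^3),\ |F|\le1,\ F(0)=0\}.
$$
Integrands of this form are jointly convex, and the corresponding surface energies are lower semicontinuous [1, Thm 5.22]. So any vague limit of $\mu_n$ dominates $\mu$ in $S$. It also dominates $|D1_A|$, and hence $\mu$ on the bed. As $D_z1_{A_n}\rightharpoonup D_z1_A$, we get $\sigma(\mathbb R^3)\le\liminf\sigma_n(\mathbb R^3)$. Thus $X=(\Omega,\phi)$ is a state with $E(X)\le\mathcal E(p)$.

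By Fatou's lemma, $f$ is a profile of $X$. For fixed $R$,
$$
P_R(X_n)\to P_R(X)+\int_G\chi_R(v_1-a).
$$
Let $R\to\infty$ and use (2.7) and (4.1). This gives $P(X)=p$, so $X\in\mathcal M_p$. Each of the three parts of the energy must then converge, and $\mathbf v=\nabla\phi$. Together with the weak and a.e. convergence, this gives $\mathrm d(X_n,X)\to0$.

*The equations.* Let $X\in\mathcal M_p$. Rescaling $\phi$ gives $\mathcal E(q)\le V+Kq^2/(2p^2)$, with equality at $q=p$. Since $\mathcal E$ is unbounded, $K>0$. Put $c=K/p$. Then
$$
\mathcal E'_+(p)\le c\le\mathcal E'_-(p)\le\mathcal E(p)/p<c_*. \tag{4.2}
$$
For a family of states $X_t$ with $X_0=X$ and $P_t\ne0$, rescaling shows that $V_t+K_tp^2/(2P_t^2)$ is least at $t=0$. Take $\phi_t=\phi+t\psi$, for which $V_t\le V$. Differentiating gives the first identity in (1.2).

Next let $\Psi_t$ be the flow of $Y$. Take $\Omega_t=\Psi_t(\Omega)$, and $\phi_t=\Phi\circ\Psi_t^{-1}+cx$ on $\Omega_t$. Differentiating gives $\frac d{dt}(E_t-cP_t)=0$ at $t=0$. For a large ball $B$, the quantity $E_t-cP_t$ differs by a constant from
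$$
\beta\mu_t(B)+\int_{\Omega_t\cap B}\Big(\tfrac12|\nabla(\Phi\circ\Psi_t^{-1})|^2-\tfrac12c^2+z-1\Big).
$$
The vanishing of its derivative is the second identity in (1.2). ∎

## 5. Local regularity

Let $X\in\mathcal M_p$ with $p>p_*$, and put $\Phi=(\phi-cx)1_\Omega$. In this section **constants are independent of $p$ and $\beta$**. All balls have radius at most $1$ and lie below $z=4$. The blow-up method comes from De Giorgi, Carriero and Leaci [9]. Related regularity theorems for other free discontinuity problems are in [1, 16].

### 5.1 Cited results

We use four results.

**(P)** [9; 1, Thm 4.14, Rem. 4.15]. Let $v\in GSBV(B_1)$ have median $0$, with $\mathcal H^2(J_v)$ small. Then a truncation $\bar v=\max(a,\min(v,b))$, with $a\le0\le b$, satisfies $\|\bar v\|_{6}\le C\|\nabla v\|_2$ and $|\{\bar v\ne v\}|\le C\mathcal H^2(J_v)^{3/2}$. The $GSBV$ case follows from the $SBV$ case by truncating first. By reflection, the statement also holds on half-balls.

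**(DG)** [12, Thm 8.1]. Let $F$ minimise perimeter in $B_r$, and let $e(\rho)=\rho^{-2}\big(|D1_F|(B_\rho)-|D1_F(B_\rho)|\big)$. For $\alpha\in(0,1)$, if $e(r)$ is below a threshold depending on $\alpha$, then $e(\alpha r)\le\alpha e(r)$.

**(C)** [12, Ch. 9; 18]. Suppose sets minimise perimeter in a ball up to additive errors tending to $0$. Then a subsequence converges locally to a minimiser, and the perimeter measures converge vaguely.

**(T)** [18]. Suppose $F$ minimises perimeter in all small balls $B_\rho$ of an open subset of $\mathbb R^3$, up to the error $\Lambda\rho^{5/2}$. Then $\partial F$ is a $C^{1,1/4}$ surface. At boundary points, $|D1_F|(B_\rho)\ge\rho^2/C$ when $\Lambda\rho^{1/2}$ is small. If such sets $F_n$, with uniform constants, converge to $F$, and $\partial F_n\ni\mathbf x_n\to\mathbf x$ in the open set, then $\mathbf x\in\partial F$ and the normals converge.

### 5.2 Comparison inequalities

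Since $\mathcal E$ is $1$-Lipschitz, every state $X'$ satisfies
$$
E(X)\le E(X')+|P(X')-p|. \tag{5.1}
$$
Suppose $X'=X$ outside $B_\rho$, and put $\Phi'=(\phi'-cx)1_{\Omega'}$. Then $|P(X')-p|\le\int_{B_\rho}(|\nabla\phi|+|\nabla\phi'|)$. Using Young's inequality and $c\le1$, we get
$$
\beta\mu(\bar B_\rho)+\tfrac18\int_{B_\rho}|\nabla\Phi|^2\le\beta\mu'(\bar B_\rho)+2\int_{B_\rho}|\nabla\Phi'|^2+C\rho^3. \tag{5.2}
$$

Removing water lowers the kinetic energy. This gives an isoperimetric inequality inside the water, which is the basis of the regularity proof.

**Lemma 5.1.** *(a) $\Omega\subset\{z\le3/2\}$ up to a null set.*

*(b) Let $B_r\subset S$ with $r\le\beta$, and let $G\subset\Omega\cap B_r$ have finite perimeter. Then $\operatorname{Per}(G)\le4\mathcal H^2(\partial^*G\setminus\Gamma)$.*

*Proof.* For a set $G\subset\Omega$ of finite volume and locally finite perimeter, let $X'=(\Omega\setminus G,\phi1_{\Omega\setminus G})$. In the cases below $X'$ is a state, and it has the same profile as $X$. So $P(X')=p-\int_G\phi_x$, and (5.1) gives
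$$
\beta(\sigma-\sigma')(\mathbb R^3)+\int_G\Big(z-\tfrac32+\tfrac12(|\nabla\phi|-1)^2\Big)\le0. \tag{5.3}
$$
For $G=\Omega\cap\{z>3/2\}$ the new surface has normal $e_3$, so $\sigma'\le\sigma$. This proves (a).

In (b), the density of $\mu$ drops by one on $\partial^*G\cap\Gamma$, rises by one on $\partial^*G\setminus\Gamma$, and rises nowhere else. So (5.3) gives
$$
\operatorname{Per}(G)\le2\mathcal H^2(\partial^*G\setminus\Gamma)+\frac3{2\beta}|G|.
$$
Finally, $|G|\le\frac r3\operatorname{Per}(G)$. ∎

For admissible $v$, the coarea formula reads $\int_0^\infty\mathcal H^2(\partial^*\{|v|>t\}\setminus\Gamma)\,dt=\int|\nabla v|$. If $v$ is supported in a ball as in (b), it follows that $\|v\|_{3/2}\le C\|\nabla v\|_1$. Applying this to fourth powers of truncations gives
$$
\|v\|_6\le C\|\nabla v\|_2. \tag{5.4}
$$

### 5.3 Decay of the kinetic energy

For a ball $B_r$ define
$$
\mathbf s(r)=\frac{\mu(B_r)}{r^2},\qquad\mathbf e(r)=\frac{\mu(B_r)-|D1_A(B_r)|}{r^2},\qquad\mathbf d(r)=\frac1{\beta r^2}\int_{B_r}|\nabla\Phi|^2+\frac r\beta .
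$$
The number $r^2\mathbf e(r)$ is the minimum, over unit vectors $e$, of the mass in $B_r$ of the positive measure $\mu-e\cdot D1_A$. So it is monotone under inclusion of balls, and it is at most $\sigma(B_r)$.

**Lemma 5.2.** *There is $C_0\ge1$ such that for each $\theta\in(0,\frac14]$ there is $\epsilon>0$ with the following property. Suppose one of these cases holds.*

- *(I) $B_r\subset S$, $r\le\beta$ and $\mathbf e(r)\le\epsilon$. Put $\bar\Phi=\Phi$.*
- *(II) $B_r$ is centred on the bed and $\mathbf s(r)\le\epsilon$. Let $m_0$ be a median of $\Phi$ on $\Omega\cap B_r$, and let $\bar\Phi-m_0$ be the truncation of $(\Phi-m_0)1_\Omega$ given by (P).*

*Then for some constant $m$*
$$
\int_{\Omega\cap B_{\theta r}}\Big(|\nabla\bar\Phi|^2+\frac{|\bar\Phi-m|^2}{(\theta r)^2}\Big)\le C_0\theta^3\int_{B_r}|\nabla\Phi|^2. \tag{5.5}
$$

*Proof.* Suppose (5.5) fails along a sequence of minimisers and balls, all of one type, with $\epsilon\to0$. Rescale the balls to $B_1$. Subtract from $\Phi_n$ its median on $\Omega_n\cap B_1$, and multiply by a constant. We obtain functions $u_n$ and $\bar u_n$, zero off $\Omega_n$, such that $\int_{B_1}|\nabla u_n|^2\le1$ and the left side of (5.5) is at least $C_0\theta^3$ for every $m$.

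*A level-set estimate in case (I).* There is $\gamma>0$ such that every $G\subset\Omega_n\cap B_1$ of finite perimeter with $|G|\le\gamma$ satisfies
$$
|G\cap B_{3/4}|^{2/3}\le Cb,\qquad b=\mathcal H^2(B_1\cap\partial^*G\setminus\Gamma_n). \tag{5.6}
$$
Indeed, by Lemma 5.1(b), $g(\rho)=|G\cap B_\rho|$ satisfies $g^{2/3}\le C_1(b+g')$ almost everywhere. If $g(3/4)^{2/3}>2C_1b$, then $g'\ge g^{2/3}/(2C_1)$ on $(\frac34,1)$. This forces $g(1)\ge(24C_1)^{-3}$, which is impossible for small $\gamma$.

If $|\Omega_n\cap B_1|\le\gamma$, then (5.6) shows that $\Omega_n\cap B_{3/4}$ is null, and (5.5) holds trivially. So $|\Omega_n\cap B_1|>\gamma$.

*The limit.* In case (I), $\mu_n(B_1)$ is bounded because $|D1_{A_n}(B_1)|\le4\pi$. Along a subsequence $A_n\to A_\infty$ and $\mu_n\rightharpoonup e\cdot D1_{A_\infty}$ for some unit vector $e$. Hence $A_\infty$ has constant normal. So $\Omega_n\to\Omega_\infty=B_1\cap H$, where $H$ is an open half-space (possibly containing $B_1$), and $\mu_n\to0$ locally in $\Omega_\infty$. In case (II) the same holds with $H=S$, since the relative isoperimetric inequality gives $|A_n\cap B_1|\le C\mu_n(B_1)^{3/2}$.

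Apply Ambrosio's theorem to all truncations of $u_n$, and then Poincaré's inequality in $\Omega_\infty$, using that the median is $0$. We find $u\in H^1(\Omega_\infty)$, extended by zero, such that $u_n\to u$ in measure and $\nabla u_n\rightharpoonup\nabla u$ in $L^2$.

By (1.2), $u$ is harmonic with zero Neumann data on $B_1\cap\partial H$. Even reflection gives $|\nabla u|\le C$ on $H\cap B_{1/2}$. So there is $m$ with $|u-m|\le C\theta$ on $H\cap B_{2\theta}$.

*Strong convergence.* We claim that $\bar u_n$ is bounded in $L^6(B_{1/2})$. In case (II) this is (P), which also gives $|\{\bar u_n\ne u_n\}|\to0$.

In case (I), choose $k$ with $|\{|u_n|>k\}|\le\gamma$ for all large $n$. Apply (5.6) to $\{|u_n|>t\}$ for $t>k$ and use the coarea formula. This bounds $u_n$ in $L^1(B_{3/4})$. Let $v=T_Nu_n$, and let $\chi$ be a cutoff between $B_{1/2}$ and $B_{3/4}$. By (5.4) and Hölder's inequality,
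$$
\|\chi^3v\|_6\le C+C\|\chi^2v\|_2\le C+C\|\chi^3v\|_6^{3/5}\|v\|_{L^1(B_{3/4})}^{2/5}.
$$
Letting $N\to\infty$ proves the claim. In both cases, therefore, $\bar u_n\to u$ in $L^2(B_{1/2})$.

*Conclusion.* Test (1.2) with $\chi^2(\bar u_n-m)1_{\Omega_n}$, where now $\chi$ is a cutoff between $B_\theta$ and $B_{2\theta}$. This gives
$$
\int\chi^2|\nabla\bar u_n|^2=-2\int_{\Omega_n}\chi(\bar u_n-m)\nabla\chi\cdot\nabla u_n\ \longrightarrow\ -2\int_{\Omega_\infty}\chi(u-m)\nabla\chi\cdot\nabla u\le C\theta^3 .
$$
So the left side of (5.5) is at most $C\theta^3+o(1)$, with $C$ absolute. This is a contradiction if $C_0>C$. ∎

### 5.4 Two regularity criteria

**Proposition 5.3.** *There is $\epsilon_1>0$ with the following property. If $B_r\subset S$ and $\mathbf e(r)+\mathbf d(r)\le\epsilon_1$, then every $\mathbf x\in B_{r/2}$ is regular. Moreover, for $\rho\le r/16$ and $A'\triangle A\Subset B_\rho(\mathbf x)$,*
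$$
\mu(B_\rho(\mathbf x))\le|D1_{A'}|(B_\rho(\mathbf x))+C\rho^2(\rho/r)^{1/2}. \tag{5.7}
$$

*Proof.* Fix $\theta<2^{-12}$ with $C_0\theta\le\theta^{1/2}$. Fix $\epsilon$ so that Lemma 5.2 applies with both $\theta$ and $\frac14$, and so that $64\epsilon$ is below the threshold in (DG) for $\alpha=16\theta$.

Consider any ball in $S$ with $\mathbf e(r)\le\epsilon$ and $\mathbf d(r)\le1$. Lemma 5.2 gives
$$
\mathbf d(\theta r)\le\theta^{1/2}\mathbf d(r). \tag{5.8}
$$
Let $A'\triangle A\Subset B_{r/8}$. Take $m$ from (5.5) with $\frac14$ in place of $\theta$, and a cutoff $\chi$ between $B_{r/6}$ and $B_{r/4}$. Use (5.2) with $\Omega'=S\setminus A'$ and $\Phi'=m+(1-\chi)(\Phi-m)$ on $\Omega'$. This potential is constant in $\Omega'\cap B_{r/6}$, so
$$
\mu(B_{r/8})\le|D1_{A'}|(B_{r/8})+Cr^2\mathbf d(r). \tag{5.9}
$$

We claim that for some $\delta\in(0,1)$, the conditions $\mathbf e(r)\le\epsilon$ and $\mathbf d(r)\le\delta$ imply $\mathbf e(\theta r)\le\epsilon$. If not, rescale a sequence of counterexamples with $\mathbf d\to0$ to $r=1$. By (5.9) with $A'=A_n$, we have $\mathcal H^2(J_n\cap B_{1/8})\to0$. By (5.9) and (C), the sets $A_n$ converge in $B_{1/8}$ to a perimeter minimiser $F$, and $\mu_n\rightharpoonup|D1_F|$. The excess of $F$ satisfies $e(1/8)\le64\epsilon$. So (DG) gives
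$$
\limsup\mathbf e_n(\theta)\le4e(2\theta)\le2^{12}\theta\epsilon<\epsilon,
$$
a contradiction.

Let $\epsilon_1=\frac14\min(\epsilon,\delta)$. The claim and (5.8) can be iterated starting from $B_{r/2}(\mathbf x)$, for any $\mathbf x\in B_{r/2}$. This gives $\mathbf d(\theta^kr/2)\le\theta^{k/2}$ for all $k$, and (5.9) yields (5.7).

Taking $A'=A$ in (5.7) shows that the rectifiable set $J$ has density zero throughout $B_{r/2}$, so it is null there. By (T), $\partial A$ is $C^{1,1/4}$. By (1.2), $\Phi$ is a weak solution of the Neumann problem, so it is $C^{1,1/4}$ up to the boundary. The second identity in (1.2) now says that $\beta\kappa=\Pi$ weakly on $\partial A$, with $\Pi$ Hölder continuous. Hence $\partial A$ is $C^{2,1/4}$. Alternating Schauder estimates for $\Phi$ and $\partial A$ gives smoothness and (1.1). ∎

**Proposition 5.4.** *There is $\epsilon_2>0$ such that, if $B_r$ is centred on the bed and $\mathbf s(r)+\mathbf d(r)\le\epsilon_2$, then $\mu(B_{r/4})=0$. In particular, all points of $B_{r/4}\cap\bar S$ are regular.*

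*Proof.* Apply Lemma 5.2(II), with $\theta$ to be chosen. The set $G=(A\cup\{\bar\Phi\ne\Phi\})\cap B_r$ has volume at most $C\mathbf s(r)^{3/2}r^3$. Choose generic radii $\rho_1\in(\theta r/4,\theta r/2)$ and $\rho_2\in(3\theta r/4,\theta r)$ with
$$
\mathcal H^2(G\cap\partial B_{\rho_i})\le C\theta^{-1}\mathbf s(r)^{3/2}r^2 .
$$
Let $\Omega'=\Omega\cup(S\cap B_{\rho_1})$, and let $\chi$ be a cutoff between $B_{\theta r/2}$ and $B_{3\theta r/4}$. Put $\Phi'=m+(1-\chi)(\bar\Phi-m)$ in $\Omega'\cap B_{\rho_2}$, and $\Phi'=\Phi$ outside $B_{\rho_2}$.

This removes all surface in $B_{\rho_1}$ and creates surface only in $G\cap\partial B_{\rho_i}$. So (5.2) and (5.5) give
$$
(\mathbf s+\mathbf d)(\theta r/4)\le C\theta\,\mathbf d(r)+C\theta^{-3}\mathbf s(r)^{3/2}\le\tfrac12(\mathbf s+\mathbf d)(r),
$$
provided we choose first $\theta$ and then $\epsilon_2$ small.

Iterate this at each point of the bed in $B_{r/2}$. At such points $(\mathbf s+\mathbf d)(\rho)\le C\epsilon_2$ for $\rho\le r/2$, and $\mathbf s(\rho)\to0$ as $\rho\to0$. So $\Gamma_0$ is null in $B_{r/2}$.

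Now let $\mathbf x=(\xi,z)\in S\cap B_{r/4}$. Since $B_z(\mathbf x)\subset B_{2z}((\xi,0))$, the ball $B_z(\mathbf x)$ has $\mathbf s+\mathbf d\le C\epsilon_2$. For small $\epsilon_2$, Proposition 5.3 applies to it, and the lower density bound in (T) shows that $\mathbf x\notin\partial A$. Hence $\mu(B_{r/4})=0$. Finally, $\Phi$ is smooth up to the bed by reflection. ∎

## 6. Proof of Theorems 2 and 3

**Lemma 6.1.** *Let $X_n$ be minimisers as in Theorem 1, with Bond numbers $\beta_n\ge\beta_0>0$. Suppose that $\sigma_n(\hat D_3)+K_n(D_3)/\beta_n\to0$. Then along a subsequence $A_n\to\{z>h\}$ in $\hat D_3$, for some $h\in[0,\frac32]$. If $h>0$, then $X_n$ is classical over $D_1$ for large $n$, and $1+\eta_n\to h$ in $C^1(D_1)$. If $h=0$, the greatest height of water over $D_1$ tends to $0$.*

*Proof.* By (2.2) the perimeters are bounded, and any limit set satisfies $|D1_A|\le D_z1_A$. With Lemma 5.1(a), this gives the first assertion, and also $\mu_n\rightharpoonup\mathcal H^2|_{\{z=h\}}$.

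For fixed $r$, all balls $B_r\subset\hat D_3$ satisfy $\mathbf e+\mathbf d\le Cr/\beta_0+o(1)$. So for each small $r$ and all large $n$, Proposition 5.3 applies to every such ball contained in $S$. By (T), the points of $\partial A_n$ over $\bar D_1$ with $z\ge r$ converge uniformly to the plane $z=h$, and their normals converge uniformly to $e_3$. This settles the case $h=0$.

If $h>0$, Proposition 5.4 also shows that $\mu_n$ vanishes in a fixed layer along the bed over $\bar D_1$. Every vertical line over $D_1$ then crosses $\partial A_n$ only transversally and only from water to air. So it crosses exactly once. ∎

**Theorem 2(2) and Theorem 3(1).** Apply Lemma 6.1 to translates of a fixed minimiser that move to infinity. In the second case apply it to arbitrary translates of minimisers with $p\to0$. In both cases $E_n(D_3)\to0$, which forces $h=1$. The conclusions follow by contradiction. That $c\to1$ as $p\to0$ follows from (4.2) and $\mathcal E_+'(p)\to\mathcal E'_+(0)=1$.

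**Theorem 2(1).** The set $\Sigma$ is closed by definition. It is bounded by part (2) and Lemma 5.1(a). We use three standard density results [1, §§2.9, 3.5].

- Since $|\nabla\Phi|^2$ is locally integrable, $\mathbf d(r)\to0$ at $\mathcal H^2$-almost every point.
- At almost every point outside $\Gamma$, $\mathbf s(r)\to0$, and hence $\mathbf e(r)\to0$.
- At almost every point of $\partial^*A$, $\mathbf e(r)\to0$.

Propositions 5.3 and 5.4 therefore show that almost every point of $\bar S\setminus(J\cup\Gamma_0)$ is regular.

**Theorem 2(3).** We bound the local energy independently of $p$ by removing the water over $D_4$. For $R>1$ let
$$
g(\xi)=2\min\Big(1,\frac{\log_+(|\xi|/4)}{\log R}\Big),\qquad G=\Omega\cap\{z>g(\xi)\}.
$$
By Lemma 5.1(a), $G$ lies over $D_{4R}$ and $|G|\le CR^2$. After $G$ is removed, $\sigma'$ vanishes over $D_3$. The new surface lies in the graph of $g$, whose excess area is at most $\frac12\int|\nabla g|^2\le C/\log R$. So (5.3) gives
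$$
\sigma(\hat D_3)+\frac{K(D_3)}{4\beta}\le\frac C{\log R}+\frac{CR^2}\beta,
$$
with $C$ absolute. Take $R=\beta^{1/4}$. The right side tends to $0$ as $\beta\to\infty$, uniformly in $p$ and in the centre of the disc. Lemma 6.1 now gives the assertion by contradiction.

**Theorem 3(2).** The statements about $\mathcal E$ and $c$ follow from Proposition 3.2 and (4.2). Let $d=\operatorname{dist}(\operatorname{spt}\mu,\{z=0\})\le1$, and suppose $d>0$. The layer $\{0<z<d\}$ is then filled with water, and $\phi$ is smooth there up to the bed. Put
$$
f(\xi)=\frac2d\int_0^{d/2}\phi(\xi,z)\,dz .
$$
Then $\int|\nabla f|^2\le2K/d$, and $\eta\le\frac12$ by Lemma 5.1(a). On $\frac12$-good lines, $|\phi-f|^2\le C\int\phi_z^2\,dz$. With (2.3), this gives $Q_f(\mathbb R^2)\le C\mathcal E(p)/d$, where $C$ depends on $\beta$. By (2.7),
$$
p\le C\mathcal E(p)/d\le Cp^{2/3}/d .
$$
Hence $d\le Cp^{-1/3}$. ∎
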